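\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\G}{\Gamma}
\newcommand{\Go}{\Gamma^{\circ}}
\newcommand{\s}{\sigma}
\newcommand{\pphi}{\varphi}
\newcommand{\veps}{\varepsilon}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\rk}{\mathrm{rk}\,}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\dist}{\mathrm{dist}}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{remark}{Remark}

\title{Hilbert--Schmidt stability of groups generated by the reflections in the sides of a hyperbolic polygon}
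\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we study unitary involutions $s_1,\ldots,s_l$ which satisfy the relations $(s_js_{j+1})^{m_j}=1$, where $s_{l+1}=s_1$, up to a small error in the normalized Hilbert--Schmidt norm. We show that they are close to an exact solution of the same size, uniformly in the size. In particular, the right-angled Coxeter group of the pentagon is Hilbert--Schmidt stable, which settles a question left open by Spaas. The same holds for triangle groups, and in fact for every cocompact discrete group of isometries of the hyperbolic plane. For the proof, we regard the involutions as a fixed point of an anti-symplectic involution on a space of connections. This symmetry forces the Yang--Mills flow, started from a suitable perturbation, to converge to a connection which is exactly flat on almost the whole bundle.
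\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{AMS subject classification: 20F55, 53D20, 53D30, 46L10}
\footnotetext{keywords: Hilbert--Schmidt stability, Coxeter groups, triangle groups, momentum maps, anti-symplectic involutions}}

\section{Introduction}

The group generated by the reflections in the sides of a polygon with angles $\pi/m_1,\ldots,\pi/m_l$ ($l\geq3$, $m_j\geq2$) has presentation
$$W=\langle s_1,\ldots,s_l~|~s_j^2=(s_js_{j+1})^{m_j}=1\rangle,\qquad s_{l+1}=s_1 .$$
A unitary representation of $W$ is thus a cyclic list of involutions in $U(n)$, each tied to the next by one equation. Suppose that these equations only hold approximately, the error being measured by the normalized Hilbert--Schmidt norm $\|x\|_2=(\frac1n\tr x^*x)^{1/2}$. Is there an exact solution nearby?

A finitely presented group is called \emph{Hilbert--Schmidt stable} (\emph{stable}, for short) if the answer is positive uniformly in $n$. This means that for every $\kappa>0$ there is $\delta>0$ such that, for all $n$, elements of $U(n)$ satisfying the relations within $\delta$ lie within $\kappa$ of elements of $U(n)$ satisfying them exactly. Stability was proved for $\Z^2$ by Glebsky in \cite{Gle}, for virtually abelian groups by Hadwin and Shulman in \cite{HS}, and for virtually free groups by Gerasimova and Shchepin in \cite{GS}. It fails for the product of two free groups of rank two, by a theorem of Ioana \cite{Ioa}. Spaas proved in \cite{Spa} that right-angled Artin and Coxeter groups of chordal graphs are stable. He pointed out that the right-angled Coxeter group of the pentagon, which is $W$ for $l=5$ and $m_j=2$, remained an open case.

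When the polygon is hyperbolic, the closest result known to us is that of Fournier-Facio and Willett \cite{FFW}. It gives \emph{very flexible} stability: an approximate solution is close to a corner of an exact one, whose size is not controlled. For permutations in place of unitary matrices, Lazarovich, Levit and Minsky proved in \cite{LLM} that surface groups are stable if the size may increase slightly. Here we answer the question for $W$ without changing the size.

\begin{thmintro}\label{thm_coxeter}
Given $l\geq3$, integers $m_1,\ldots,m_l\geq2$ and $\kappa>0$, there exists $\delta>0$ with the following property. For any $n$ and any involutions $s_1,\ldots,s_l\in U(n)$ such that $\|(s_js_{j+1})^{m_j}-1\|_2\leq\delta$ for all $j$, there are involutions $s'_1,\ldots,s'_l\in U(n)$ such that $(s'_js'_{j+1})^{m_j}=1$ and $\|s_j-s'_j\|_2\leq\kappa$ for all $j$. In particular, the right-angled Coxeter group of every cycle is stable.
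\end{thmintro}

Involutions are allowed to be trivial here. In the right-angled case, the theorem says that $l$ orthogonal projections, each of which almost commutes with its two neighbours on a cycle, are close to projections which commute exactly with their neighbours. Our second result concerns the rotation subgroup of $W$, which for $l=3$ is a triangle group.

\begin{thmintro}\label{thm_rotation}
For all $l\geq3$ and $m_1,\ldots,m_l\geq2$, the group
$$\langle u_1,\ldots,u_l~|~u_j^{m_j}=u_1\ldots u_l=1\rangle$$
is stable.
\end{thmintro}

Theorems \ref{thm_coxeter} and \ref{thm_rotation} are proved in subsection \ref{end}. In the hyperbolic case these groups contain surface groups of finite index, but we know of no principle carrying stability from a subgroup of finite index to the whole group. Torsion creates difficulties of its own. The multiplicities of the eigenvalues of the $u_j$ must satisfy the inequalities of Agnihotri--Woodward \cite{AW} and Belkale \cite{Bel} exactly, and those of an approximate solution need not. Representations may also be rigid, leaving no room to perturb them.

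The guiding idea is taken from Schaffhauser \cite{Sch}. The relation $u_1\ldots u_l=1$ is a momentum map equation, and its solutions which come from products of involutions are fixed points of an anti-symplectic involution $\beta$, compatible with the momentum map in the sense of O'Shea and Sjamaar \cite{OS}. In \cite{Sch} the factors are anti-unitary and $\beta$ acts on a product of conjugacy classes. Our factors are unitary, and $\beta$ will act on the space of connections of Atiyah and Bott \cite{AB}, as in the work of Ho and Liu \cite{HL} on non-orientable surfaces. We use $\beta$ away from the zero level of the momentum map. The Yang--Mills flow of a fixed point of $\beta$ converges to a sum of projectively flat connections whose slopes are symmetric about $0$. Consequently, a summand occupying more than half of the bundle is \emph{exactly} flat.

To produce such a summand, and to keep it close to the initial data, we first perturb at random. Perturbing before following a momentum map flow is the strategy of Kwok, Lau, Lee and Ramachandran for the Paulsen problem \cite{KLLR}. Our perturbation is built from an $\ell^2$-cocycle, in the spirit of \cite{Shl}, and is controlled by a covering argument of the kind introduced by Voiculescu \cite{Voi}.

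After some background on stability and on groups of isometries of the hyperbolic plane $\HH$, we describe the space of connections and the involution $\beta$. We then give a criterion, independent of the rank, for a flat connection to exist near a given one. In the last section we show how to meet this criterion. When $\beta$ is not available, an equivariant Riemann--Roch computation takes its place. The shape of the polygon plays no part, and what we obtain is the following more general statement (theorem \ref{main}).

\begin{thmintro}
Every cocompact discrete group of isometries of $\HH$, orientation-preserving or not, is stable.
\end{thmintro}

Torsion-free groups, for which the question appears in \cite{BL}, are not excluded, although our concern is with reflections and rotations.

\section{Background on stability and on groups of isometries of the hyperbolic plane}

We write $\tau=\frac1n\tr$ for the normalized trace and $\|x\|_1=\tau(|x|)$. A \emph{contraction} is an element of operator norm at most $1$. Let $\calU$ be a non-principal ultrafilter on $\mathbb{N}$. Limits in the index $k$ are taken along $\calU$, and ``for most $k$'' means on a set belonging to $\calU$.

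Given positive integers $n_k$, let $M$ be the tracial ultraproduct of the algebras $M_{n_k}(\C)$. It consists of the sequences bounded in operator norm, modulo those with $\lim\|x_k\|_2=0$, and is a von Neumann algebra with trace $\tau$. A homomorphism $\pphi:\G\to U(M)$ \emph{lifts} if it is induced by representations $\rho_k:\G\to U(n_k)$. A finitely presented group is stable if and only if all such homomorphisms lift (see \cite{AP}).

Countable orthogonal families of projections and finite systems of matrix units in $M$ can be represented by families of the same kind in the $M_{n_k}(\C)$. In particular, a non-zero corner $pMp$ is again an ultraproduct of matrix algebras.

\begin{lem}\label{sums}
Let $\G$ be finitely generated and let $\pphi:\G\to U(M)$ be a homomorphism.
\begin{enumerate}
\item[(i)] If $\pphi$ is a pointwise $\|\cdot\|_2$-limit of homomorphisms which lift, then $\pphi$ lifts.
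\item[(ii)] Let $1=\sum p_j$, where the $p_j$ are countably many projections commuting with $\pphi(\G)$. If every $\pphi p_j:\G\to U(p_jMp_j)$ lifts, then $\pphi$ lifts.
\end{enumerate}
\end{lem}

\begin{proof}
Statement (i) is a diagonal argument. For (ii), keep finitely many summands, use the trivial representation on the complement, and apply (i).
\end{proof}

\begin{thm}\emph{\cite{GS}}\label{vfree}
Finitely generated virtually free groups are stable.
\end{thm}

From now on, $\G$ is a cocompact discrete group of isometries of $\HH$ and $\G_+$ is its orientation-preserving subgroup. Choose a torsion-free normal subgroup $\Lambda$ of finite index in $\G$, contained in $\G_+$. The finite group $G=\G/\Lambda$ acts faithfully on the closed Riemann surface $\Sigma=\Lambda\backslash\HH$, of genus $\mathsf{g}\geq2$, and $G_+=\G_+/\Lambda$ acts holomorphically. When $\G\neq\G_+$, we fix an orientation-reversing element $\s\in\G$, and also write $\s$ for its image in $G$.

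Choose a closed disc $D\subset\HH$ whose translates under $\G$ are pairwise disjoint, and a smaller concentric open disc $D'$. Let $Y$ be the universal cover of $\HH\setminus\G D'$, and let $\Go$ be the group of all lifts to $Y$ of elements of $\G$. Then
$$\G=\Go/\langle\!\langle w\rangle\!\rangle,$$
where $w$ is the class of a loop around $D'$. Homomorphisms defined on $\G$ will also be regarded as defined on $\Go$.

The group $\Go$ contains the fundamental group of $\Sigma^{\circ}=\Sigma\setminus GD'$ with index $|G|$, so it is finitely generated and virtually free. Hence it acts on a tree with finite vertex stabilizers \cite{KPS}. After attaching a free orbit of pendant edges, we may assume that this tree has a vertex $o$ with trivial stabilizer. If $\G=\G_+$, we have the usual presentation
\begin{equation}\label{presentation}
\Go=\langle x_1,y_1,\ldots,x_h,y_h,c_1,\ldots,c_l~|~c_j^{m_j}=1\rangle,\qquad w=\prod[x_j,y_j]\prod c_j .
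\end{equation}

Let $\Go_+$ be the inverse image of $\G_+$. We fix finite generating sets $\calS$ of $\Go_+$ and $\calS'$ of $\Go$, and put
$$\dist(\rho,\rho')=\max_{x\in\calS'}\|\rho(x)-\rho'(x)\|_2,\qquad d_\rho a=\big(\rho(x)a\rho(x)^{-1}-a\big)_{x\in\calS}.$$
Families indexed by $\calS$ carry the Hilbert sum norm. The letter $C$ stands for constants which depend only on $\G$ and on the fixed choices, and \emph{never on the size of the matrices}. We write $\ell^2$ for the left regular representation of $\G$ on real-valued functions.

\begin{lem}\label{group}
\begin{enumerate}
\item[(i)] Every $\gamma\neq1$ in $\G$ has infinitely many conjugates under $\G_+$.
\item[(ii)] There exist a cocycle $\zeta:\G\to\ell^2$ and vectors $z_x\in\ell^2$, $x\in\calS$, such that
$$\sum_{x\in\calS}(x^{-1}z_x-z_x)=0,\qquad\sum_{x\in\calS}\langle\zeta(x),z_x\rangle=1 .$$
\end{enumerate}
\end{lem}

\begin{proof}
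(i) Otherwise $\gamma$ commutes with a subgroup of finite index. It then fixes the attracting points of the hyperbolic elements of that subgroup, and these are dense in the circle at infinity.

(ii) In the disc model, put $f(\gamma)=\mathrm{Re}(\gamma^{-1}0)$ and $\zeta(\gamma)=\gamma f-f$. Two points at bounded hyperbolic distance from each other, and at distance about $R$ from $0$, are at Euclidean distance $O(e^{-R})$. There are $O(e^R)$ orbit points within distance $R$ of $0$, so $\zeta(\gamma)\in\ell^2$.

As $\G_+$ is not amenable, the map $u\mapsto(xu-u)_{x\in\calS}$ on $\ell^2$ has closed range. This range does not contain $(\zeta(x))_x$, for otherwise $f$ would tend to a constant at infinity on $\G_+$. We take for $(z_x)$ a multiple of the component of $(\zeta(x))_x$ orthogonal to the range.
\end{proof}

\section{The space of connections and its anti-symplectic involution}

We first replace approximate representations of $\G$ by exact representations of $\Go$, and these by connections.

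\begin{defi}
A \emph{pair} $(\rho,X)$ consists of a representation $\rho:\Go\to U(n)$ and a Hermitian matrix $X$ such that $e^{iX}=\rho(w)$. When $\G=\G_+$, we also require $\tr X=0$.
\end{defi}

\begin{lem}\label{pairs}
Assume that $\lim n_k=\infty$. Let $\psi:\Go\to U(M)$ be a homomorphism and put $v=\psi(w)-1$. There are pairs $(\rho_k,X_k)$ such that $(\rho_k)$ lifts $\psi$, the $X_k$ have operator norm at most $3\pi$, and $X=(X_k)\in M$ satisfies
$$\|X\|_2^2+\|iX-v\|_1\leq C\big(\|v\|_2^2+|\tau(v)|\big).$$
Any lift with $\det\rho_k(w)=1$ may be used.
\end{lem}

\begin{proof}
A lift exists by theorem \ref{vfree}. Choose $X_k$ with spectrum in $(-\pi,\pi]$. The estimate follows from $|t|\leq\frac\pi2|e^{it}-1|$ and $|e^{it}-1-it|\leq t^2/2$ on this interval. The same bound then holds for $|\tau(X)|$.

If $\G=\G_+$, we first arrange, if necessary, that $\det\rho_k(w)=1$. To do so, multiply one eigenvalue of each $\rho_k(c_j)$ by $\det\rho_k(c_j)^{-1}$. By \eqref{presentation} this is still a lift, and now $\tr X_k\in2\pi\Z$. We make $X_k$ traceless by shifting $|\tr X_k|/2\pi$ of its eigenvalues by $\pm2\pi$. The correction has $1$-norm $|\tau(X_k)|$ and squared $2$-norm $2\pi|\tau(X_k)|$.
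\end{proof}

Let $(\rho,X)$ be a pair. The representation $\rho$ defines a flat Hermitian $G$-bundle on $\Sigma^\circ$. Let $(r,\vartheta)$ be polar coordinates on $D$. With a suitable orientation of $w$, this bundle has a unitary frame over $D\setminus D'$ in which the connection is $d-iX\,d\vartheta/2\pi$. This frame differs from a parallel one by $e^{iX\vartheta/2\pi}$. We use it to extend the bundle over $D$, with the connection $d-iX\,\chi(r)\,d\vartheta/2\pi$, where $\chi$ is smooth and non-decreasing, vanishes near $0$, and equals $1$ outside $D'$.

Transporting this by $G$ to the other discs, we obtain a Hermitian $G$-bundle $E$ on $\Sigma$ with a $G$-invariant unitary connection $A$. All of $G$ acts $\C$-linearly on the fibres. The curvature vanishes on $\Sigma^\circ$, and $iF_A=X\omega$ on $D$, where $\omega$ is a fixed non-negative $2$-form of integral $1$. We have $\deg E=0$: either $\tr X=0$, or the contributions of $D$ and $\s D$ cancel.

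Norms of sections are $L^2$-norms for the hyperbolic metric and the trace $\frac1n\tr$. A \emph{test section} is a smooth $G_+$-invariant section $a$ of $\End\,E$ whose values are Hermitian contractions. We associate to it the Hermitian contraction $a_0=\int_Da\,\omega$, computed in the above frame. Then
\begin{equation}\label{pairing}
\int_\Sigma\tau(iF_A\,a)=|G_+|\Big(\tau(Xa_0)-\tau\big(X(\s^{-1}a)_0\big)\Big),
\end{equation}
the second term being absent if $\G=\G_+$. Note that $\s^{-1}a$ is again a test section, and that its covariant derivative has the same norm as that of $a$.

\begin{lem}\label{poincare}
For every test section $a$, with $N=\|\nabla_Aa\|+\|X\|_2$, we have
$$\|d_\rho a_0\|\leq CN,\qquad\|a-\tau(a_0)\|\leq C\big(\|a_0-\tau(a_0)\|_2+N\big).$$
\end{lem}

\begin{proof}
Fix a compact connected Lipschitz domain $\Omega\subset Y$ containing a fundamental domain of $\Go_+$, its translates by $\calS\cup\calS'$, and the lift $0\leq\vartheta\leq2\pi$ of $D\setminus D'$. Let $\rho'$ be another unitary representation of $\Go$. Let $T$ be a matrix-valued function on $Y$ such that $T(xy)=\rho'(x)T(y)\rho(x)^{-1}$ for all $x\in\Go_+$, and let $\overline T$ be its mean on $\Omega$. The Poincar\'e inequality, applied entry by entry, and a comparison on $\Omega\cap x^{-1}\Omega$ give
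\begin{equation}\label{average}
\|T-\overline T\|_{L^2(\Omega)}+\|\rho'(x)\overline T\rho(x)^{-1}-\overline T\|_2\leq C\|\nabla T\|_{L^2(\Sigma^\circ)}
\end{equation}
for $x\in\calS$. If $T$ is equivariant under all of $\Go$, this also holds for $x\in\calS'$.

Apply \eqref{average} to $a$. In the frame over $D$ we have $\|da\|_{L^2(D)}\leq CN$, so $\|a-a_0\|_{L^2(D)}\leq CN$. On the annulus the two frames differ by unitaries within $\|X\|_2$ of $1$. Hence $\|a_0-\overline a\|_2\leq CN$, and both estimates follow.
\end{proof}

A unitary connection $A$ defines a holomorphic structure $\db_A$. We write $\mu=\deg/\rk$ for the slope. If $P$ is the orthogonal projection onto a holomorphic subbundle $S$, the Chern--Weil formula reads
\begin{equation}\label{CW}
\frac{2\pi}{n}\deg S+\frac12\|\nabla_AP\|^2=\int_\Sigma\tau(iF_AP).
\end{equation}
The bundle has a unique Harder--Narasimhan filtration, whose graded pieces are semistable with strictly decreasing slopes. Since $\deg E=0$, each step of the filtration has non-negative degree. If $A$ is $G_+$-invariant, so is the filtration.

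The space of unitary connections is symplectic, and $A\mapsto*F_A$ is a momentum map for the gauge group \cite{AB}. The gradient flow of its squared norm is described by the following theorem of R\aa de and Daskalopoulos, which refines Donaldson's proof \cite{Don} of the Narasimhan--Seshadri theorem.

\begin{thm}[Yang--Mills flow]\emph{\cite{Rad,Das}}\label{flow}
Let $A_0$ be a smooth unitary connection on $E$. The equation $\dot A_t=-d_{A_t}^*F_{A_t}$ has a unique solution for $t\geq0$. It satisfies $\db_{A_t}=g_t\db_{A_0}g_t^{-1}$, where $\dot g_t=-(i*F_{A_t})g_t$ and $g_0=1$. It converges in the Sobolev space $H^1$ to a Yang--Mills connection $A_\infty$. The bundle splits into $A_\infty$-parallel subbundles $E_\mu$, on which $i*F_{A_\infty}=2\pi\mu/\mathrm{Area}(\Sigma)$, and these have the same ranks and slopes as the Harder--Narasimhan pieces of $\db_{A_0}$.
\end{thm}

The limit is smooth after a gauge transformation of class $H^2$, which is all the regularity we need.

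Suppose that $\G\neq\G_+$. On the space of $G_+$-invariant connections, $\beta(A)=\s\cdot A$ is an involution, whose fixed points are the $G$-invariant connections. Since $\s$ reverses the orientation of $\Sigma$, the map $\beta$ is an anti-symplectic isometry, and
\begin{equation}\label{compatible}
*F_{\beta(A)}=-\s\cdot(*F_A).
\end{equation}
This is the compatibility with the momentum map used in \cite{OS,Sch}. Here are its consequences for the flow.

\begin{prop}\label{involution}
Let $A_0$ be $G$-invariant. Then $A_t$ and $A_\infty$ are $G$-invariant and $g_t$ is $G_+$-invariant. If $\G\neq\G_+$, then
$$\s\cdot g_t=(g_t^*)^{-1}\qquad\text{and}\qquad\s E_\mu=E_{-\mu}.$$
\end{prop}

\begin{proof}
The first assertions follow from uniqueness. By \eqref{compatible}, the Hermitian section $H_t=i*F_{A_t}$ satisfies $\s\cdot H_t=-H_t$. Thus $\s\cdot g_t$ and $(g_t^*)^{-1}$ both solve $\dot y=H_ty$ with $y(0)=1$. For $t=\infty$, the same identity shows that $\s$ exchanges the eigenbundles of opposite eigenvalues.
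\end{proof}

In the orientation-preserving case we shall rely on generic connections instead.

\begin{prop}\label{generic}
Suppose that $\G=\G_+$. Let $\calO$ be a non-empty open set of smooth $G$-invariant unitary connections on $E$.
\begin{enumerate}
\item[(i)] For some connection in $\calO$, every step $S$ of the Harder--Narasimhan filtration satisfies $H^1(\Sigma,\Hom(S,E/S))^G=0$.
\item[(ii)] If $E$ carries a flat $G$-invariant unitary connection, then some connection in $\calO$ is semistable.
\end{enumerate}
\end{prop}

\begin{proof}
(i) We use the following facts from \cite[sections 7, 14 and 15]{AB}. The Harder--Narasimhan polygon is upper semicontinuous, and only finitely many polygons lie below a given one. The connections with a given polygon form a submanifold, with normal space $H^1(\End\,E/\End'E)$, where $\End'E$ consists of the endomorphisms preserving the filtration.

Choose a connection whose polygon is minimal in $\calO$. Nearby invariant connections have the same polygon, so every invariant $(0,1)$-form with values in $\End\,E$ is tangent to this submanifold. Its image in $H^1(\Hom(S,E/S))$ therefore vanishes. By averaging, every invariant class is such an image.

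(ii) By \cite{Fal}, a holomorphic bundle on $\Sigma$ is semistable if and only if its tensor product with some non-zero holomorphic bundle $F$ has $H^0=H^1=0$. Choose $F$ for the flat structure $\db_1$, which is semistable, and let $\db_0$ come from $\calO$. The operators $\db_0+t(\db_1-\db_0)$, $t\in\C$, acting on sections of $E\otimes F$, form a holomorphic Fredholm family which is invertible at $t=1$. It is then invertible outside a discrete set, hence for arbitrarily small $t$.
\end{proof}

\section{Flat connections near an indecomposable pair}

The flow decreases the curvature, but a priori it may travel far in doing so. In this section we show that it does not, provided that the matrices which almost commute with $\rho$ satisfy the following two conditions.

\begin{defi}\label{indec}
Let $\nu>0$. A pair $(\rho,X)$ is \emph{$\nu$-indecomposable} if there exists $\delta\in(0,\nu]$ such that $\|X\|_2\leq\delta$ and, for every Hermitian contraction $a\in M_n(\C)$:
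\begin{enumerate}
\item[(a)] if $\|d_\rho a\|\leq\delta^{1/3}$, then $|\tau(Xa)|\leq\delta^2$;
\item[(b)] if $\|d_\rho a\|\leq\delta/\nu$, then $\|a-\tau(a)\|_2\leq\nu$.
\end{enumerate}
\end{defi}

\begin{thm}\label{criterion}
There exists $\nu_0>0$, independent of $n$, with the following property. Let $(\rho,X)$ be $\nu$-indecomposable with $\nu\leq\nu_0$, and let $(E,A)$ be the associated bundle. Then, for every $G$-invariant unitary connection $A_0$ in some neighbourhood $\calO$ of $A$:
\begin{enumerate}
\item[(i)] one Harder--Narasimhan piece $B$ of $\db_{A_0}$ satisfies $\rk B\geq(1-C\nu^2)n$ and $|\mu(B)|\leq C\nu^2$;
\item[(ii)] if $\G\neq\G_+$, then $\mu(B)=0$;
\item[(iii)] if $\mu(B)=0$, there is a representation $\rho':\G\to U(n)$ with $\dist(\rho,\rho')\leq C\nu^{1/2}$.
\end{enumerate}
\end{thm}

As in \cite{Don,UY}, the proof controls a complex gauge transformation by means of the Chern--Weil formula. We apply that formula to the graph of the transformation.

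\begin{proof}
Take $\calO$ so small in the $C^1$-topology that replacing $A$ by $A_0$ changes the covariant derivative of any contraction-valued section by at most $\delta$ in norm, and the integral \eqref{pairing} by at most $\delta^2$. Let $a$ be a test section such that
\begin{equation}\label{hyp}
\|\nabla_{A_0}a\|^2\leq2\int_\Sigma\tau(iF_{A_0}a)+C\delta^2 ,
\end{equation}
and let $m(a)$ be the mean of $\tau(a)$ over $\Sigma$. We claim that, if $\nu_0$ is small enough,
\begin{equation}\label{concl}
\Big|\int_\Sigma\tau(iF_{A_0}a)\Big|\leq C\delta^2,\qquad\|a-m(a)\|\leq C\nu .
\end{equation}
Indeed, $\|X\|_1\leq\delta$, so \eqref{pairing} and \eqref{hyp} give $\|\nabla_Aa\|\leq C\delta^{1/2}$. By lemma \ref{poincare}, condition (a) applies to $a_0$, and to $(\s^{-1}a)_0$ if $\G\neq\G_+$. This proves the first inequality. Returning to \eqref{hyp}, we find $\|\nabla_Aa\|\leq C\delta$, whence $\|d_\rho a_0\|\leq C\delta\leq\delta/\nu$. Condition (b) and lemma \ref{poincare} give the second inequality, since $m(a)$ is the scalar closest to $a$.

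(i) Let $P$ be the projection onto a step $S$ of the filtration. It is a test section, and it satisfies \eqref{hyp} by \eqref{CW}, because $\deg S\geq0$. With $r=\rk S/n$, we get from \eqref{concl} and \eqref{CW}
$$r(1-r)\leq C\nu^2,\qquad0\leq\deg S\leq C\delta^2n .$$
So the rank of every step is within $C\nu^2n$ of $0$ or of $n$. The piece $B$ is the one across which the rank jumps from the first range to the second.

(ii) Run the flow from $A_0$. By proposition \ref{involution}, the bundles $E_{\mu(B)}$ and $E_{-\mu(B)}$ both have rank $\rk B>n/2$. They must coincide.

(iii) By theorem \ref{flow}, the integral of $\tau(|{*F_{A_\infty}}|)$ equals $4\pi/n$ times the largest degree of a step, so it is at most $C\delta^2$. Fix $t$ so large that the same bound, with another constant, holds for $A_t$, and that $\|A_t-A_\infty\|\leq\delta$.

Put $g=\lambda g_t$ with $\lambda>0$. The graph of $g$ is a holomorphic subbundle of degree $0$ of $(E\oplus E,A_0\oplus A_t)$. The projection onto it is
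$$\begin{pmatrix}a&b^*\\ b&a'\end{pmatrix},\qquad a=(1+g^*g)^{-1},\quad b=ga,\quad0\leq a'\leq1 .$$
We choose $\lambda$ so that $m(a)=\frac12$ and $b$ is $G$-invariant. If $\G=\G_+$, invariance is automatic and $\lambda$ is given by the intermediate value theorem. Otherwise we take $\lambda=1$: the identity $\s\cdot g=(g^*)^{-1}$ gives $\s\cdot a=1-a$ and $\s\cdot b=b$.

Formula \eqref{CW} for the graph yields
$$\|\nabla_{A_0}a\|^2+2\|\nabla b\|^2\leq2\int_\Sigma\tau(iF_{A_0}a)+C\delta^2 .$$
By \eqref{concl}, we have $\|\nabla b\|\leq C\delta$ and $\|a-\frac12\|\leq C\nu$. Moreover $(2b)^*(2b)=1-(2a-1)^2$.

The subbundle $E_0$ is a flat $G$-bundle for $A_\infty$, of rank $n'\geq(1-C\nu^2)n$. It therefore comes from a representation $\rho_0:\G\to U(n')$. Let $T$ be $2b$ followed by the projection onto $E_0$. This is a $G$-invariant contraction-valued section of $\Hom(E,E_0)$. Its covariant derivative for $A$ and $A_\infty$ has norm at most $C\delta$, and the mean of $\tau(T^*T)$ is at least $1-C\nu^2$. By \eqref{average}, there is a contraction $\overline T:\C^n\to\C^{n'}\subset\C^n$ with
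$$\|\overline T\|_2\geq1-C\nu,\qquad\|\rho_0(x)\overline T-\overline T\rho(x)\|_2\leq C\nu\quad(x\in\calS').$$
Write $\overline T=u|\overline T|$ with $u\in U(n)$. Then $\|\overline T-u\|_2^2\leq1-\|\overline T\|_2^2\leq C\nu$, and $\rho'=u^{-1}(\rho_0\oplus1)u$ is the required representation.
\end{proof}

\section{Approximate representations as limits of indecomposable pairs}

We now prove the main theorem. The first three subsections construct indecomposable pairs, at the cost of a slight increase in size. The fourth shows that the slope of the dominant piece vanishes, and the last one recovers the original size.

\subsection{Almost invariant matrices}

We call $\pphi:\G\to U(M)$ \emph{weakly mixing} if the von Neumann algebra generated by $\pphi(\G)$ has no finite-dimensional direct summand. Equivalently, the action of $\G$ on $L^2(M)$ by left multiplication has no non-zero finite-dimensional subrepresentation. This property passes to $\G_+$, to summands $\pphi p$ and to finite direct sums. It forces $\lim n_k=\infty$.

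Let $\pphi$ be weakly mixing, and let $(\rho_k)$ be a lift of $\pphi$ as a homomorphism of $\Go$. Denote by $V_{k,t}\subset M_{n_k}(\C)$ the sum of the eigenspaces of $d_{\rho_k}^*d_{\rho_k}$ with eigenvalues at most $t$. Denote by $\mathcal{A}_{k,t}$ the set of Hermitian contractions $a$ with $\|d_{\rho_k}a\|\leq t$.

\begin{lem}\label{thin}
The quantity $h(t)=\lim_k\dim V_{k,t}/n_k^2$ tends to $0$ with $t$. If $t^{1/2}\leq\kappa/4$, then $\mathcal{A}_{k,t}$ contains a $\kappa$-net with at most $(1+4/\kappa)^{2\dim V_{k,t}}$ elements.
\end{lem}

\begin{proof}
Conjugation by a unitary $u$ has normalized trace $|\tau(u)|^2$ on $M_n(\C)$. So the spectral distribution of $d_{\rho_k}^*d_{\rho_k}$ converges in moments to the spectral measure of $\sum_{x\in\calS}(2-x-x^{-1})$ on $L^2(M)\otimes\overline{L^2(M)}$, at the vector $1\otimes1$. By weak mixing, this tensor product has no non-zero $\G_+$-invariant vector. The limit measure thus has no atom at $0$, which proves the first assertion.

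Every element of $\mathcal{A}_{k,t}$ is within $t^{1/2}$ of its projection to $V_{k,t}$. A maximal $\kappa$-separated subset therefore projects injectively to a $\kappa/2$-separated subset of the unit ball of $V_{k,t}$, and we compare volumes.
\end{proof}

\subsection{A generic copy of the regular representation}

Assume in addition that $\pphi$ has a \emph{regular summand}. By this we mean a projection $e\in M$ commuting with $\pphi(\G)$, such that $\veps=\tau(e)>0$ and $\tau(e\pphi(\gamma))=0$ for all $\gamma\neq1$.

A \emph{central sequence} is a sequence $(a_m)$ of Hermitian contractions of $M$ such that $\|d_\pphi a_m\|\to0$. For a Hermitian $a\in M$, put
\begin{align*}
Q(a)&=2\veps\tau(a^2)+2\tau(ea^2)-4\tau(ea)\tau(a)\\
&=2\veps\|a-\tau(a)\|_2^2+2\tau\big(e(a-\tau(a))^2\big).
\end{align*}
The next lemma provides the directions in which we shall deform $\pphi$. Its first statement will give condition (a) of definition \ref{indec}, and the other two will give condition (b).

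\begin{lem}\label{J}
There is a bounded $\R$-linear map $J$ from $\ell^2$ to the Hermitian part of $L^2(M)$, with $J(\gamma u)=\pphi(\gamma)J(u)\pphi(\gamma)^{-1}$, such that for every central sequence $(a_m)$ and all $u,v\in\ell^2$:
\begin{enumerate}
\item[(i)] $\tau(a_m[Ju,Jv])\to0$;
\item[(ii)] $\langle[Ju,a_m],[Jv,a_m]\rangle-\langle u,v\rangle Q(a_m)\to0$;
\item[(iii)] $\langle d_\pphi a_m,b_m\rangle=o(\|d_\pphi a_m\|)$, where $b_m=([Jz_x,a_m])_{x\in\calS}$.
\end{enumerate}
\end{lem}

\begin{proof}
Represent $e$ by projections $e_k$. Fix a preimage in $\Go$ of each $\gamma\in\G$, so that $\rho_k(\gamma)$ makes sense. For $U\in U(n_k)$, put $Z=Ue_k+e_kU^*$ and $Z_\gamma=\rho_k(\gamma)Z\rho_k(\gamma)^{-1}$. Let $\Pi_{k,t}$ be the orthogonal projection of $M_{n_k}(\C)$ onto the span of the components of the elements of $d_{\rho_k}V_{k,t}$. Its rank is at most $|\calS|\dim V_{k,t}$.

Consider the following countable list of functions $\Phi(U,a)$, where $a$ is a Hermitian contraction:
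\begin{itemize}
\item $\tau(ZyZy')$, where each of $y,y'$ has the form $\rho_k(\gamma)^{-1}a^j\rho_k(\gamma')$ with $0\leq j\leq2$;
\item $\|\Pi_{k,t}[Z_\gamma,a]\|_2$, where $t>0$ is rational.
\end{itemize}
Each is Lipschitz in both variables for $\|\cdot\|_2$, uniformly in $k$. If $U$ is Haar distributed in $U(n)$, then $\mathbb{E}\,UyU=0$, $\mathbb{E}\,UyU^*=\tau(y)$ and $\mathbb{E}|\tau(Uy)|^2=\|y\|_2^2/n^2$. Hence
\begin{equation}\label{means}
\begin{gathered}
\mathbb{E}\,\tau(ZyZy')=\tau(e_ky)\tau(y')+\tau(y)\tau(e_ky'),\\
\mathbb{E}\,\|\Pi_{k,t}[Z_\gamma,a]\|_2\leq4\,(|\calS|\dim V_{k,t})^{1/2}/n_k .
\end{gathered}
\end{equation}
By concentration of measure on $U(n)$ (see \cite{MM}), a real function which is $L$-Lipschitz for $\|\cdot\|_2$ deviates from its mean by more than $\kappa$ with probability at most $2\exp(-c\kappa^2n^2/L^2)$, where $c>0$ is absolute.

We combine this with a union bound over the nets of lemma \ref{thin}. For each $N$ we obtain $t_N>0$ such that, with probability tending to $1$ along $\calU$, the first $N$ functions of the list satisfy
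$$\sup_{a\in\mathcal{A}_{k,t_N}}|\Phi(U,a)-\mathbb{E}\,\Phi(\cdot,a)|\leq1/N .$$
By a diagonal choice, we find $U_k$ which, for every $N$, satisfy this condition for most $k$. From now on, $Z$ and $Z_\gamma$ denote the resulting elements of $M$. Along any central sequence, the difference between each function of the list and its mean tends to $0$.

Let $y_m,y'_m$ each be one of the sequences $1,a_m,a_m^2$. For $\gamma\neq1$ we have $\tau(e\pphi(\gamma)y_m)\to0$. Indeed, this number changes by $o(1)$ when $\gamma$ is conjugated by an element of $\G_+$. By lemma \ref{group}(i) we may average over any number $N$ of distinct conjugates $\gamma_j$, and the average of the $e\pphi(\gamma_j)$ has $2$-norm $(\veps/N)^{1/2}$. The first line of \eqref{means} now gives
\begin{equation}\label{wick}
\tau(Z_\gamma y_mZ_{\gamma'}y'_m)-\mathbf{1}_{\gamma=\gamma'}\big(\tau(ey_m)\tau(y'_m)+\tau(y_m)\tau(ey'_m)\big)\longrightarrow0 .
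\end{equation}
In particular the $Z_\gamma$ are orthogonal, of squared norm $2\veps$, so we may set $Ju=\sum u(\gamma)Z_\gamma$. Statements (i) and (ii) follow from \eqref{wick} when $u,v$ are finitely supported, and then in general by continuity.

For (iii), embed $L^2(M)$ in the Hilbert space ultraproduct of the $M_{n_k}(\C)$, on which the operators $d=(d_{\rho_k})$ and $\Pi_t=(\Pi_{k,t})$ act. Split $a_m=a'+a''$ along $V_{k,t}$ and its orthogonal complement. Then $\|da'\|\leq\|da_m\|$ and $\|a''\|\leq t^{-1/2}\|da_m\|$, so
$$|\langle da_m,b_m\rangle|\leq\|da_m\|\big(\|\Pi_tb_m\|+t^{-1/2}\|d^*b_m\|\big).$$
By lemma \ref{group}(ii),
$$d^*b_m=\sum_{x\in\calS}\big[J(x^{-1}z_x),\ \pphi(x)^{-1}a_m\pphi(x)-a_m\big].$$
This tends to $0$, since in each bracket the first entry is a fixed element of $L^2(M)$, while the second is bounded in $M$ and tends to $0$ in $2$-norm. Finally, approximate the $z_x$ by finitely supported vectors. The second line of \eqref{means} and lemma \ref{thin} show that $\limsup_m\|\Pi_tb_m\|\to0$ as $t\to0$.
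\end{proof}

\subsection{Deformation into indecomposable pairs}

\begin{prop}\label{deform}
Let $\pphi:\G\to U(M)$ be weakly mixing with a regular summand, and let $\nu>0$. There are pairs $(\rho_k,X_k)$ which are $\nu$-indecomposable for most $k$, and such that the homomorphism $\psi=(\rho_k)$ of $\Go$ satisfies $\dist(\psi,\pphi)<\nu$.
\end{prop}

\begin{proof}
We first integrate the cocycle $iJ\zeta$ over $\Go$. Consider the affine action $u\mapsto\gamma u+\zeta(\gamma)$ of $\Go$ on $\ell^2$. Finite subgroups have fixed points, so there is an equivariant map $f$ from the vertices of our tree to $\ell^2$, with $f(o)=0$. For $\gamma\in\Go$, let $o=o_0,o_1,\ldots,o_N=\gamma o$ be a path, and set
$$\xi_j=iJ\big(f(o_j)-f(o_{j-1})\big),\qquad\pphi_\eta(\gamma)=e^{\eta\xi_1}\cdots e^{\eta\xi_N}\pphi(\gamma).$$
The exponentials are unitaries of $M$, defined by functional calculus. Backtracking does not affect the product, and equivariance shows that $\pphi_\eta$ is a homomorphism of $\Go$. Note that $\sum\xi_j=iJ\zeta(\gamma)$.

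Let $\eta\to0^+$ and put $v_j=e^{\eta\xi_j}-1$. By dominated convergence, $v_j=\eta\xi_j+o(\eta)$ in $L^2$ and $v_j=\eta\xi_j+\frac12\eta^2\xi_j^2+o(\eta^2)$ in $L^1$. The $v_j$ are bounded and tend to $0$ strongly. So a product of two or more of them is $o(\eta)$ in $L^2$, and a product of three or more is $o(\eta^2)$ in $L^1$. Hence
\begin{equation}\label{first}
\pphi_\eta(\gamma)=\big(1+i\eta J\zeta(\gamma)\big)\pphi(\gamma)+o(\eta)\quad\text{in }L^2 .
\end{equation}
For $\gamma=w$ we have $\pphi(w)=1$ and $\sum\xi_j=0$. Thus $\|\pphi_\eta(w)-1\|_2=o(\eta)$, and
$$\pphi_\eta(w)=1+\eta^2q+o(\eta^2)\quad\text{in }L^1,\qquad q=\frac12\sum_{j<j'}[\xi_j,\xi_{j'}].$$
As $\tau(q)=0$, lemma \ref{pairs} gives pairs lifting $\pphi_\eta$ whose logarithms define $X_\eta\in M$ with
$$\|X_\eta\|_2=o(\eta),\qquad\|iX_\eta-\eta^2q\|_1=o(\eta^2).$$

Let $s(\eta)$ be the supremum of $|\tau(X_\eta a)|$ over the Hermitian contractions $a\in M$ with $\|d_{\pphi_\eta}a\|\leq\eta^{1/3}$. Any choice of such elements along a sequence $\eta_m\to0$ is a central sequence. So $s(\eta)=o(\eta^2)$ by lemma \ref{J}(i), and we may choose $\delta(\eta)$ with
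$$\max\big(\|X_\eta\|_2,\ s(\eta)^{1/2}\big)<\delta(\eta)=o(\eta).$$

Next, let $\eta_m\to0$ and let $a_m$ be Hermitian contractions with $\|d_{\pphi_{\eta_m}}a_m\|\leq\delta(\eta_m)/\nu$. By \eqref{first}, we have $\|d_\pphi a_m\|=O(\eta_m)$. So $(a_m)$ is central, and \eqref{first} gives more precisely
$$d_{\pphi_{\eta_m}}a_m=d_\pphi a_m+i\eta_m\big([J\zeta(x),a_m]\big)_{x\in\calS}+o(\eta_m).$$
Take the scalar product with the bounded sequence $b_m$. The left side contributes $o(\eta_m)$, and so does $d_\pphi a_m$ by lemma \ref{J}(iii). By lemmas \ref{J}(ii) and \ref{group}(ii), the remaining term contributes $i\eta_mQ(a_m)+o(\eta_m)$. Therefore $Q(a_m)\to0$, and so $\|a_m-\tau(a_m)\|_2\to0$.

Consequently, for $\eta$ small enough and $\delta=\delta(\eta)$, both implications of definition \ref{indec} hold in $M$, with strict inequalities in their conclusions. They then hold in $M_{n_k}(\C)$ for most $k$, since counterexamples for most $k$ would define one in $M$.
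\end{proof}

\subsection{Vanishing of the dominant slope}

Let $\pphi$ be any weakly mixing homomorphism, and let $0<\veps<1$. Put $n'_k=\lfloor n_k\veps/(1-\veps)\rfloor$. As $\G$ is residually finite, it has representations $\lambda_k$ of dimension $n'_k$ whose normalized characters tend to $0$ away from the identity. One may take multiples of the regular representations of slowly growing finite quotients, completed by a trivial summand. Then
$$\pphi^\veps=\pphi\oplus(\lambda_k),$$
with values in the ultraproduct of the $M_{n_k+n'_k}(\C)$, is weakly mixing and has a regular summand of trace $\veps$.

\begin{prop}\label{flexible}
For every $\kappa>0$ there exists $\veps\in(0,\kappa)$ such that $\pphi^\veps$ is at distance less than $\kappa$ from a homomorphism of $\G$ which lifts.
\end{prop}

\begin{proof}
If $\G\neq\G_+$, any $\veps$ will do: apply proposition \ref{deform} to $\pphi^\veps$ with $\nu$ small, and then theorem \ref{criterion}(ii) and (iii).

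Suppose that $\G=\G_+$. There are finitely many couples $(\gamma,y)\in G\times\Sigma$ with $\gamma\neq1$ and $\gamma y=y$. The \emph{type} $\theta(S)$ of a non-zero $G$-bundle $S$ is the vector, indexed by these couples, of the normalized traces of $\gamma$ on $S_y$. For non-zero holomorphic $G$-bundles $S$ and $R$, put
$$\mathrm{ind}(S,R)=\frac{|G|}{\rk S\;\rk R}\Big(\dim H^0(\Hom(S,R))^G-\dim H^1(\Hom(S,R))^G\Big).$$
Average over $G$ the holomorphic Lefschetz formula \cite{AB2}, using Riemann--Roch for the identity element. This gives
\begin{equation}\label{RR}
\mathrm{ind}(S,R)=\mu(R)-\mu(S)-(\mathsf{g}-1)+\mathsf{b}\big(\theta(S),\theta(R)\big),
\end{equation}
where $\mathsf{b}$ is a real bilinear form depending only on the action of $G$ on $\Sigma$. For the bundle of a pair $(\rho,X)$, the entries of the type are the numbers $\tau(\rho(c))$, for certain fixed elements $c\in\Go$ with non-trivial image in $\G$. Let $\theta_0$ be the vector of the $\tau(\pphi(c))$.

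For each large integer $j$, set $\veps=1/j$ and $\nu=\veps^2$, and apply proposition \ref{deform} to $\pphi^\veps$. In the neighbourhood $\calO$ of theorem \ref{criterion}, choose a connection as in proposition \ref{generic}(i). For most $k$ we obtain a holomorphic $G$-bundle $E=E_{j,k}$ of degree $0$, with dominant piece $B=B_{j,k}$ and $|\mu(B)|\leq C\nu$. Every $G$-equivariant subquotient $R$ of $E$ of rank at least $\rk B$ satisfies
\begin{equation}\label{types}
\|\theta(R)-(1-\veps)\theta_0\|\leq C\nu .
\end{equation}
For each $j$, either $\mu(B_{j,k})\leq0$ for most $k$, or $\mu(B_{j,k})\geq0$ for most $k$. One of these alternatives occurs for infinitely many $j$. We keep only these $j$, and the corresponding $k$. We shall show that $E_{j,k}$ is semistable when $j$ is large. Then $\mu(B)=0$, and theorem \ref{criterion}(iii) finishes the proof.

Consider the first alternative. Let $S$ be \emph{any} non-zero holomorphic $G$-bundle all of whose Harder--Narasimhan slopes are positive. There is no non-zero holomorphic map $S\to B_{j,k}$, so $\mathrm{ind}(S,B_{j,k})\leq0$. Letting $j\to\infty$ in \eqref{RR} and \eqref{types}, we find
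\begin{equation}\label{horn}
\mathsf{b}\big(\theta(S),\theta_0\big)\leq\mu(S)+\mathsf{g}-1 .
\end{equation}
Now suppose that $E=E_{j,k}$ is not semistable. Let $S\neq0$ be the step of its filtration formed by the pieces of positive slope. The quotient $R=E/S$ has negative slope and has $B$ among its pieces. By \eqref{RR}, \eqref{types} and \eqref{horn},
$$\mathrm{ind}(S,R)\leq-\veps\big(\mu(S)+\mathsf{g}-1\big)+C\nu\leq-\veps+C\veps^2 .$$
For large $j$ this is negative, which contradicts $H^1(\Hom(S,R))^G=0$.

In the second alternative, $\mathrm{ind}(B_{j,k},R)\leq0$ for every $R$ all of whose slopes are negative. This gives $\mathsf{b}(\theta_0,\theta(R))\leq\mathsf{g}-1-\mu(R)$. If $E$ is not semistable, take for $S$ the step formed by the pieces of non-negative slope, and $R=E/S$. Now \eqref{types} applies to $S$, and we obtain $\mathrm{ind}(S,R)\leq-\veps+C\veps^2$ as before.
\end{proof}

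\subsection{Return to the original size}\label{end}

When the commutant of $\pphi(\G)$ contains small projections, we can make room for the regular summand by discarding one of them. The opposite case is the subject of the next proposition.

\begin{prop}\label{ergodic}
Let $\pphi:\G\to U(M)$ be weakly mixing, and assume that only the scalars of $M$ commute with $\pphi(\G)$. Then $\pphi$ lifts.
\end{prop}

\begin{proof}
Let $N$ be the commutant of $\pphi(\G_+)$ in $M$, and suppose first that $N=\C$. Pairs $(\rho_k,X_k)$ given by lemma \ref{pairs} for $\psi=\pphi$ satisfy $\lim\|X_k\|_2=0$. For every $\nu>0$, they are $\nu$-indecomposable for most $k$, with $\delta=\|X_k\|_2^{1/2}+1/k$. Indeed, condition (a) is automatic, and a failure of (b) for most $k$ would produce a non-scalar element of $N$. If $\G\neq\G_+$, we conclude by theorem \ref{criterion} and lemma \ref{sums}(i).

If $\G=\G_+$, we choose the lift with more care. By proposition \ref{flexible}, $\tau\circ\pphi$ is a pointwise limit of normalized characters of finite-dimensional representations of $\G$. Take multiples of these, completed by trivial summands. Since $\lim n_k=\infty$, a diagonal argument gives representations $\rho'_k:\G\to U(n_k)$ whose normalized characters tend to $\tau\circ\pphi$.

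Changing $o(n_k)$ eigenvalues of each $\rho_k(c_j)$, we may assume by \eqref{presentation} that $\rho_k(c_j)$ is conjugate to $\rho'_k(c_j)$ for all $j$. Then $\det\rho_k(w)=1$, so this lift may be used in lemma \ref{pairs}. Moreover, $\rho_k$ and $\rho'_k$ are joined by a path of representations of $\Go$. The bundle $E$ of $(\rho_k,X_k)$ and the flat bundle of $\rho'_k$ are therefore isomorphic as Hermitian $G$-bundles over $\Sigma^\circ$.

The obstruction to extending this isomorphism over the free orbit of discs $GD'$ lies in $\pi_1(U(n))=\Z$. Multiplied by $|G|$, it is the difference of the degrees, so it vanishes. Thus $E$ carries a flat invariant unitary connection. By proposition \ref{generic}(ii), the set $\calO$ of theorem \ref{criterion} contains a semistable connection. For this connection $\mu(B)=0$, and we conclude as before.

Finally, suppose that $N\neq\C$, so that $\G\neq\G_+$. Conjugation by $\pphi(\s)$ is an involution of $N$ which fixes only the scalars. The product of two odd elements is scalar. It follows that $N=\C p\oplus\C(1-p)$, where $p$ is a projection and $\pphi(\s)p\,\pphi(\s)^{-1}=1-p$. So $\pphi$ is induced from $\pphi p:\G_+\to U(pMp)$, which is weakly mixing and has scalar commutant. Represent by matrices the matrix units generated by $\pphi(\s)p$. Lift $\pphi p$ by the case already treated, applied to the group $\G_+$. The induced representations, completed by trivial summands of dimension $o(n_k)$, lift $\pphi$.
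\end{proof}

\begin{thm}\label{main}
Every homomorphism $\pphi:\G\to U(M)$ lifts. Consequently, $\G$ is stable.
\end{thm}

\begin{proof}
The von Neumann algebra generated by $\pphi(\G)$ is the sum of countably many matrix algebras and of an algebra without finite-dimensional summand. On a matrix summand, $\pphi$ lifts: we lift the matrix units and complete by a trivial summand. By lemma \ref{sums}(ii), we may therefore assume that $\pphi$ is weakly mixing.

Take a maximal orthogonal family of minimal projections in the commutant of $\pphi(\G)$ in $M$. The corresponding summands lift by proposition \ref{ergodic}. Using lemma \ref{sums}(ii) again, we may assume that the commutant has no minimal projection. For every $\kappa\in(0,1)$, it then contains a projection $p=(p_k)$ of trace $1-\kappa$.

Apply proposition \ref{flexible} to $\pphi p$. The resulting representations have dimension at most $\rk p_k/(1-\veps)$ with $\veps<\kappa$, which is at most $n_k$ for most $k$. We realize them on subspaces of $\C^{n_k}$ containing the ranges of the $p_k$, and complete them by trivial summands. The homomorphism so obtained is within $\kappa+2\kappa^{1/2}$ of $\pphi$. Lemma \ref{sums}(i) concludes the proof.
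\end{proof}

\begin{proof}[Proof of theorems \ref{thm_coxeter} and \ref{thm_rotation}]
If $\sum1/m_j<l-2$, then $W$ is the reflection group of a compact hyperbolic polygon, and the group of theorem \ref{thm_rotation} is its orientation-preserving subgroup. Theorem \ref{main} applies to both. Otherwise, both groups are finite or virtually $\Z^2$, and they are stable by \cite{HS}.
\end{proof}

\begin{remark}
Because it passes through ultraproducts, the proof gives no explicit dependence of $\delta$ on $\kappa$. It also says nothing about two other cases left open in \cite{Spa}, the right-angled Artin groups of cycles of length at least five and the right-angled Coxeter group of $K_{3,3}$, since these groups do not act properly on a surface.
\end{remark}

\end{document}
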